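\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbW}{\mathbb{W}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\fru}{\mathfrak{u}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
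\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{corollaryintro}{Corollary}
\newtheorem*{conjectureintro}{Shafarevich conjecture}
\newtheorem*{splitting}{Splitting Criterion}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\newtheorem*{exampleintro}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Shafarevich beyond maximal Albanese dimension]{The Shafarevich conjecture beyond maximal Albanese dimension}
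\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich conjecture for all canonically polarized varieties whose general Albanese fiber has dimension at most one, and for a class of varieties with a Morse one-form whose Albanese fibers may have any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a number field $K\subset\bbC$ and a finite set $\Sigma$ of its primes, and put $R=\cO_{K,\Sigma}$. A variety is \emph{canonically polarized} if it is smooth, projective and geometrically connected with ample canonical bundle. Its Hilbert polynomial is computed with that bundle. Such a variety over $K$ has \emph{good reduction} if it is the generic fiber of a smooth projective $R$-scheme with relatively ample canonical bundle. Our subject is the following statement:

\begin{conjectureintro}
For each $P\in\bbQ[t]$, the canonically polarized varieties over $K$ with good reduction and Hilbert polynomial $P$ form finitely many isomorphism classes.
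\end{conjectureintro}

For curves this is a theorem of Faltings \cite{Fa1}. In higher dimension, the published results that do not depend on a classification rest on the method of Lawrence and Venkatesh \cite{LV}. Lawrence and Sawin \cite{LS} applied it to hypersurfaces in abelian varieties, Lu \cite{Lu} to certain complete intersections, and Kr\"amer and Maculan \cite{KM1} to subvarieties of high codimension. The closest work to ours is \cite{KM2}. There Kr\"amer and Maculan treat $d$-folds whose Albanese morphism is unramified with ample normal bundle, assuming $h^0(\Omega^1)\ge 2d+2$ and two conditions on Euler characteristics. In all these cases the Albanese morphism is finite. We remove the hypotheses of \cite{KM2} and allow Albanese fibers of positive dimension.

\subsection{Albanese fibers of dimension at most one}
The \emph{Albanese dimension} of a smooth projective variety is the dimension of its image in its Albanese variety.

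\begin{theoremintro}\label{thm:A}
Let $P\in\bbQ[t]$ have degree $d$. Consider the canonically polarized varieties $Y$ over $K$ with good reduction and Hilbert polynomial $P$ such that $Y_\bbC$, or one of its connected finite \'etale covers, has Albanese dimension at least $d-1$. They form finitely many $K$-isomorphism classes.
\end{theoremintro}

A variety with globally generated cotangent bundle has Albanese dimension $d$, so this contains \cite[th.~A and B]{KM2}. For surfaces the hypothesis holds as soon as there is a nonzero one-form. Since the dimension and the canonical volume leave only finitely many Hilbert polynomials, in the next dimension we get:

\begin{corollaryintro}
Up to $K$-isomorphism, only finitely many canonically polarized threefolds over $K$ with good reduction and given volume carry one-forms $\xi,\xi'$ with $\xi\wedge\xi'\ne0$.
\end{corollaryintro}

The bound $d-1$ is the natural limit for a statement of this shape. With $d-2$ in its place, one would obtain the conjecture for all surfaces by taking products with a fixed curve, and we do not prove that.

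\subsection{Albanese fibers of any dimension}
To go further one has to exclude such products. We call a holomorphic one-form \emph{Morse} if its zero scheme is finite and reduced.

\begin{definitionintro}
A smooth complex projective variety $Y$ has \emph{linked Morse forms} if there is a morphism $a\colon Y\to A$ to an abelian variety such that $a^*\xi$ is Morse for some $\xi\in H^0(A,\Omega^1_A)$ and one of the following holds:
\begin{enumerate}
\item[(a)] the pairs $(y,\xi)$ with $a^*\xi$ Morse and vanishing at $y$ form a connected variety;
\item[(b)] in the decomposition of $Ra_*\bbC$ into shifted simple perverse sheaves, at most one term has nonzero Euler characteristic.
\end{enumerate}
\end{definitionintro}

\begin{exampleintro}
If $\Omega^1_Y$ is globally generated, the pairs $(y,\xi)$ with $\xi(y)=0$ form a vector bundle over $Y$. So a general one-form is Morse and (a) holds. At the other extreme, (b) holds for a Lefschetz fibration over an elliptic curve whose vanishing cycles are nonzero and conjugate up to sign. For instance, let $V$ be \emph{any} smooth projective variety of dimension $d\ge 2$, and take a Lefschetz pencil of sufficiently ample divisors on it. Pull it back along a double cover $E\to\mathbb P^1$ branched in four general points. The resulting hypersurface in $E\times V$ is canonically polarized with linked Morse forms. If $V$ is regular, its Albanese fibers have dimension $d-1$.
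\end{exampleintro}

\begin{theoremintro}\label{thm:B}
Let $P\in\bbQ[t]$. The canonically polarized varieties $Y$ over $K$ with good reduction and Hilbert polynomial $P$ such that $Y_\bbC$ has linked Morse forms fall into finitely many $K$-isomorphism classes.
\end{theoremintro}

No Torelli property or arithmetic finiteness is assumed for the Albanese fibers. We do not know whether conditions (a) and (b) can be omitted.

\subsection{Nondensity of integral points}
A variety over $\Qbar$ has \emph{dense integral points} if some finite type model over some ring $\cO_{K',\Sigma'}$ has a Zariski dense set of $\cO_{K',\Sigma'}$-points. Let $f\colon\cY\to S$ be smooth and projective, and let $a\colon \cY\to A$ be a morphism to an abelian variety. For $r\ge1$ let $\cY_r\to\cY$ be the pullback of $[r]\colon A\to A$. Write $\frg_r$ for the Lie algebra of the algebraic monodromy group of $\cY_r\to S$ on the total rational cohomology of a fiber. We say that $(f,a)$ has \emph{bounded monodromy} if $\sup_r\dim\frg_r<\infty$.

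\begin{theoremintro}\label{thm:C}
Suppose that $f$ and $a$ are defined over $\Qbar$. If $S$ has dense integral points, then $(f,a)$ has bounded monodromy.
\end{theoremintro}

The nondensity theorems of \cite{LS,KM1,KM2} require classical monodromy groups and an inequality between Hodge numbers. Neither is needed here. We use the $p$-adic period maps of \cite{LV} and the idea, due to \cite{LS}, of twisting by characters with long Frobenius orbits. The gain comes from a sharper form of the dimension count in \cite[\S11]{LV}, and from a way of finding many simple factors of $\frg_r$ without identifying them.

\subsection{Splitting}\label{sec:introsplit}
Now work over $\bbC$ and put $g=(a,f)\colon\cY\to A\times S$. We say that $(f,a)$ \emph{splits} if
\begin{equation}\label{eq:split}
Rg_*\bbC\;\simeq\;\bigoplus_j\,(\ell_j^*Q_j\otimes\pr_S^*\bbW_j)[n_j],\qquad \ell_j(x,s)=x+a_j(s),
\end{equation}
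for simple perverse sheaves $Q_j$ on $A$, nonzero local systems $\bbW_j$ on $S$, morphisms $a_j\colon S\to A$ and integers $n_j$. The next result takes the place of the big monodromy criteria in \cite{LS,KM1,KM2}.

\begin{splitting}
If $(f,a)$ has bounded monodromy, then it splits over a finite \'etale cover of $S$.
\end{splitting}

The translations $a_j$ may differ from each other, so a split family need not be isotrivial. This is seen on the threefold of Ein and Lazarsfeld \cite{EL}. Take three ramified double covers $D_i\to E$ of an elliptic curve, and divide the smooth fibers of the sum map $D_1\times D_2\times D_3\to E$ by the diagonal involution. These bidouble covers of $E^2$ vary in moduli, although each eigensheaf is constant up to translation. Theorem~\ref{thm:C} says nothing about such families. We handle them in section~\ref{sec:curves} by descending the family to an abelian variety, where Faltings' results on diophantine approximation apply. The main obstacle there is the ramification of the Torelli morphism along the hyperelliptic locus.

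\subsection*{Conventions}
The base $S$ is always smooth, connected and quasiprojective. A \emph{cover} of $S$ is a connected finite \'etale cover. The fibers $Y_s$ of $f$ have pure dimension $d$; in sections \ref{sec:LV} and \ref{sec:split} they may be disconnected. We put $\Pi(A)=\Hom(\pi_1(A),\bbC^\times)$. For $\chi\in\Pi(A)$ we write $L_\chi$ for the associated local system and $V_\chi=\bigoplus_iR^if_*a^*L_\chi$.

\section{Proof of theorems \ref{thm:A} and \ref{thm:B}}

Here we deduce the finiteness theorems from the results of the later sections.

\subsection{Bases with dense integral points}
Apart from theorem~\ref{thm:C}, the density of integral points is used only through the following property of a complex variety $S$.

\begin{condition}\label{cond}
For every cover $S'$ of $S$:
\begin{enumerate}
\item each polarizable integral variation of Hodge structure of type $(1,0),(0,1)$ on $S'$ has finite monodromy;
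\item the morphism $\alpha\colon S'\to C$ to the Albanese variety of a smooth compactification is dominant, and its image meets every prime divisor of $C$;
\item no fiber of a nonconstant morphism from $S'$ to an elliptic curve is twice a divisor.
\end{enumerate}
\end{condition}

\begin{lemma}\label{lem:faltings}
If $S$ has dense integral points, then $S_\bbC$ satisfies condition~\ref{cond}.
\end{lemma}

\begin{proof}
By Chevalley--Weil we may take $S'=S$.

(1) On a cover, the variation gives a morphism to a fine moduli space of polarized abelian varieties. If it is nonconstant, it specializes to a nonconstant morphism over $\Qbar$. But this moduli space has finitely many integral points \cite{Fa1}.

(2) A subvariety of $C$ with dense rational points is a translate of an abelian subvariety \cite{Fa3}. Since $\alpha(S)$ generates $C$, it is dense. A prime divisor disjoint from $\alpha(S)$ is defined over $\Qbar$ and is the pullback of an ample divisor on a quotient of $C$. The complement of the latter has finitely many integral points \cite[cor.~6.2]{Fa2}, a contradiction.

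(3) Suppose that the fiber of $S\to E$ over $e$ is twice a divisor. Let $E'\to E$ be a Galois cover with quaternion group, branched only at $e$, with index two. The normalization of $S\times_EE'$ is \'etale over $S$ by Abhyankar's lemma and purity. Its components dominate the genus three curve $E'$, which contradicts (2).
\end{proof}

\begin{proposition}\label{prop:isotrivial}
Let $f\colon\cY\to S$ be a family of canonically polarized varieties over $\Qbar$, where $S$ has dense integral points. If one complex fiber has Albanese dimension at least $d-1$ or has linked Morse forms, then $f$ is isotrivial.
\end{proposition}

\begin{proof}
By lemma~\ref{lem:faltings}, the relative Albanese variety becomes a product $A\times S$ on a cover. The Albanese torsor has finite order, so it acquires a section on a further cover. We get $a\colon\cY\to A$ restricting to an Albanese morphism on each fiber. By theorem~\ref{thm:C} the pair $(f,a)$ has bounded monodromy. So does $(f,q\circ a)$ for any morphism $q$ from $A_\bbC$ to an abelian variety. Each of these pairs splits on a cover by the Splitting Criterion. The Albanese dimension is constant in the family, being the largest $k$ such that $\bigwedge^{2k}H^1\to H^{2k}$ is nonzero. Now apply theorem~\ref{thm:curves} or theorem~\ref{thm:morse}.
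\end{proof}

\subsection{Integral models}
Matsusaka's theorem bounds our varieties in characteristic zero. We also need to bound their models.

\begin{lemma}\label{lem:bounded}
Given $P$, there are $m,N\ge1$ with the following property. Let $\cO$ be the local ring of $\cO_K$ at a prime not dividing $N$, and let $\cY$ be a smooth canonically polarized $\cO$-scheme with Hilbert polynomial $P$. Then $\omega^{\otimes m}$ is very ample without higher cohomology on both fibers of $\cY$.
\end{lemma}

\begin{proof}
We argue by Noetherian induction on a parameter space over $\bbQ$. It suffices to treat those $\cY$ whose geometric generic fiber occurs in a given family over a $\bbQ$-variety $T^\circ$, which we may shrink and alter. By properness of the moduli of stable varieties \cite{Ko2}, we may assume that the family extends to a stable family $\pi\colon\cX\to T$, where $T$ is smooth and projective and $\partial=T\smallsetminus T^\circ$ has simple normal crossings. By \cite{ADK} we may also assume that a modification $\tilde\cX$ of $\cX$ is log smooth over $(T,\partial)$. The pair $(\cX,\pi^*\partial)$ is log canonical \cite[th.~4.54]{Ko2}. Hence local sections of a relatively ample line bundle $\cL=\omega_{\cX/T}^{[k]}$ pull back to relative logarithmic pluricanonical forms on $\tilde\cX$. Spread all this out over $\bbZ[1/N]$, keeping $\pi$ flat with geometrically reduced fibers.

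After extending $\cO$, we get an $\cO$-point of $T$ such that the normal scheme $\cX_\cO$ has the same generic fiber as $\cY$. Since $\cY$ is proper, its pluricanonical forms are regular in codimension one on $\cX_\cO$. So sections of $\omega_\cY^{\otimes kn}$ give sections of $\cL^{\otimes n}$. Conversely, let $\cO'$ be the local ring of $\cY$ at the generic point of its special fiber. By properness $\Spec\cO'$ maps to $\tilde\cX$. A uniformizer of $\cO$ is also one of $\cO'$, so $d\log x\in\Omega^1_{\cO'/\cO}$ for every nonzero rational function $x$. Thus sections of $\cL^{\otimes n}$ are regular on $\cY$. The two section rings coincide, whence $\cY\simeq\cX_\cO$. So $\cY$ is pulled back from the open subscheme of $T$ over which $\pi$ is smooth, and there a single $m$ works.
\end{proof}

\subsection{Conclusion of the proofs}
Enlarge $\Sigma$ so that $R$ is principal and $N\in R^\times$. By lemma~\ref{lem:bounded}, each good model gives an $R$-point of the quasiprojective Hilbert scheme $\cH$ of smooth $m$-canonically embedded varieties.

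First consider the points for which $Y_\bbC$ has Albanese dimension at least $d-1$ or has linked Morse forms. Let $S$ be a resolution of an irreducible component of their Zariski closure in $\cH_K$. It has dense integral points, so the universal family over it is isotrivial by proposition~\ref{prop:isotrivial}. This leaves finitely many $\Qbar$-isomorphism classes.

Next let $\cM$ be one of the finitely many connected components of the moduli stack over $\Qbar$. Suppose that its members have an \'etale Galois cover with group $G$ and Albanese dimension at least $d-1$. The stack $\cM'$ of such covers is proper, \'etale and surjective over $\cM$. By the previous paragraph and the finiteness of automorphism groups, the points of $\cM'$ over any ring $\cO_{K',\Sigma'}$ form finitely many geometric isomorphism classes. This property descends along proper \'etale surjections \cite[th.~1.3]{JL}, so it holds for $\cM$.

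It remains to count twists. The scheme of isomorphisms between two good models is finite over $R$, and it is unramified once $\Sigma$ is large enough in terms of $\cH$. So the twists of a given $Y$ that have good reduction are trivialized by extensions of bounded degree unramified outside $\Sigma$. By Hermite--Minkowski, they are finite in number. \qed

\section{Proof of theorem \ref{thm:C}}\label{sec:LV}

\subsection{Statement}
Here and in section~\ref{sec:split} we use the following results \cite[th.~2.2, 4.1 and 5.1]{Sch}; see also \cite{KW}. Let $M$ be a constructible complex on a complex abelian variety $A$.
\begin{enumerate}
\item[(S1)] Each locus $\{\chi:\dim H^i(A,M\otimes L_\chi)\ge k\}$ is a finite union of translates of subtori $\Pi(A/B)$, where $B$ is an abelian subvariety. They are torsion translates if $M$ is semisimple of geometric origin.
\item[(S2)] If $M$ is perverse and $\chi$ is general, then $H^i(A,M\otimes L_\chi)=0$ for $i\ne0$.
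\item[(S3)] If $M$ is simple perverse, then some $M\otimes L_\chi$ is the shifted pullback of a perverse sheaf of positive Euler characteristic on a quotient $A/B$. If $M$ is of geometric origin, $\chi$ can be taken to be torsion.
\end{enumerate}

Let $b$ be the number of cells in a triangulation of $Y_s$. Every $V_\chi$ has rank at most $b$. Let $\Pi^\circ\subset\Pi=\Pi(A)$ be the open set on which this rank takes its minimum $e$. Let $\Pi_u$ be the compact torus of unitary characters, and $\Pi_u^\circ=\Pi_u\cap\Pi^\circ$. The spaces $V_{\chi,s}$ form an algebraic vector bundle on $\Pi^\circ$ with an action of $\pi_1(S,s)$. For $\gamma\in\pi_1(S,s)$ let
\[\theta_1(\chi)\ge\cdots\ge\theta_e(\chi)\]
be the logarithms of the absolute values of the eigenvalues of $\gamma$ on $V_{\chi,s}$. The functions $\exp\theta_i$ are continuous and semialgebraic on $\Pi^\circ_u$.

\begin{theorem}\label{thm:moduli}
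If $S$ has dense integral points, then for every $\gamma$ the functions $\theta_i$ are locally constant on $\Pi_u^\circ$.
\end{theorem}

\subsection{Simple factors of the monodromy}
The complex cohomology of the fibers of $\cY_r$ is $\bigoplus_{\chi\in\Pi[r]}V_\chi$, the summands being the eigenspaces of $A[r]$. The Lie algebra $\frg_r$ is semisimple \cite[4.2.9]{De1}. It carries a Hodge structure of weight zero, whose grading lies in $[-d,d]$ and preserves every ideal of $\frg_r\otimes\bbC$. Call a simple ideal of $\frg_r\otimes\bbC$ \emph{noncompact} if its Hodge grading is nontrivial. Its \emph{support} $\Xi$ is the set of $\chi\in\Pi[r]$ such that it acts nontrivially on $V_\chi$. Each simple ideal has dimension at most $b^2$, and each $\chi$ lies in the support of at most $b$ of them. Given integers $N$ and $\lambda$, call a simple ideal \emph{long} if $\Xi^{\lambda^k}\ne\Xi$ for $0<k<N$.

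\begin{lemma}\label{lem:long}
Suppose that some $\theta_i$ is not locally constant. Then there is $c>0$ with the following property. Let $N\ge2$, let $\lambda$ be large in terms of $N$, and let $r$ be prime to $\lambda$ and large in terms of $N$ and $\lambda$. Then for some $m$, the set $J$ of long ideals with $|\Xi|=m$ is nonempty and has at least $c|J|$ noncompact members.
\end{lemma}

\begin{proof}
By semialgebraicity there is a closed ball $B\subset\Pi_u^\circ$ near which $\theta_i$ is real analytic and nonconstant. Its level sets in $B$ have measure zero.

Let $x$ be the logarithm of the hyperbolic part of $\gamma$. It lies in $\frg_r\otimes\mathbb R$, and its eigenvalues on $V_\chi$ are the $\theta_j(\chi)$. Its component in an ideal with trivial Hodge grading is zero, because the polarization is definite there. Let $\chi\in\Pi[r]$ be such that $\chi_k=\chi^{\lambda^k}$ lies in $\Pi^\circ$ for $0\le k<N$. Suppose that every noncompact ideal whose support contains $\chi$ also has some $\chi_k$ with $k>0$ in its support. Each root of such an ideal is a difference of two weights of that $V_{\chi_k}$. Each weight of $V_\chi$ is a rational combination of roots of the ideals acting on $V_\chi$, with coefficients in a finite set depending only on $b$. Evaluating at $x$, we find
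\begin{equation}\label{eq:relation}
\theta_i(\chi_0)=\sum_{0<k<N}\sum_jc_{jk}\,\theta_j(\chi_k),
\end{equation}
where $(c_{jk})$ lies in a finite set depending only on $b$ and $N$.

Let $O\subset\operatorname{int}(B)\times(\Pi^\circ_u)^{N-1}$ be the open set of tuples satisfying none of these relations. By Fubini it has measure $\vol(B)$. Choose a real trigonometric polynomial on $\Pi_u^N$ that is bounded above by the indicator function of $O$ and has integral greater than $\vol(B)/2$. A nontrivial character $(y_k)\in\pi_1(A)^N$ of $\Pi_u^N$ has average zero over the tuples $(\chi^{\lambda^k})_k$ with $\chi\in\Pi[r]$, unless $\sum\lambda^ky_k\in r\pi_1(A)$. For large $\lambda$ and then large $r$, this exception does not occur in our polynomial. So the tuple lies in $O$ for a proportion at least $\vol(B)/2$ of all $\chi\in\Pi[r]$. Each such $\chi$ is in the support of a long noncompact ideal. Thus
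\[\sum_{\text{long, noncompact}}|\Xi|\;\ge\;\tfrac12\vol(B)\,|\Pi[r]|\;\ge\;\frac{\vol(B)}{2b}\sum_{\text{long}}|\Xi|.\]
Sorting the ideals by $|\Xi|$ gives the claim with $c=\vol(B)/2b$.
\end{proof}

\subsection{A dimension estimate}
Let $\frh$ be a semisimple Lie algebra over an algebraically closed field of characteristic zero, with adjoint group $H$. Let $\cF$ be the $H$-orbit of a decreasing filtration of $\frh$ defined by a cocharacter with weights in $[-d,d]$. For a parabolic subalgebra $\frp$, write $\fru$ for its nilradical and $\frl$ for its largest semisimple quotient. Any $F\in\cF$ induces filtrations on both, and we put $\deg_F\fru=\sum_ii\dim\gr^i_F\fru$.

\begin{lemma}\label{lem:dimension}
Let $\phi\in\Aut(\frh)$ be semisimple, and let $\tau$ be a Lie algebra with an automorphism and a filtration. Let $Z\subset\cF$ be the closure of the set of $F$ for which there is a $\phi$-stable parabolic $\frp$ with $\deg_F\fru\ge0$ and $(\frl,\phi,F)\simeq\tau$. Then
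\[\codim Z\;\ge\;\frac{\dim\cF}{d+1}-\dim\frh^\phi.\]
\end{lemma}

\begin{proof}
We bound the dimension of the set of pairs $(\frp,F)$. The $\phi$-stable parabolics form a variety of dimension at most $\dim(\frh/\frp)^\phi$ at $\frp$. For fixed $\frp$, the admissible filtrations of $\frl$ lie in one orbit of the centralizer of $\phi$ in $\Aut(\frl)$. This orbit has dimension at most $\dim\frl^\phi\le\dim\frp^\phi$. The two contributions add up to at most $\dim\frh^\phi$.

The parabolic subgroup with Lie algebra $\frp$ has finitely many orbits on $\cF$, and each $F$ is split by one of its cocharacters. So within one orbit, the filtrations inducing a given filtration of $\frl$ form a single orbit of the unipotent radical. Its dimension is $n_-=\dim\fru/F^0\fru$. Put $n_+=\dim F^1\fru$. The inequality $\deg_F\fru\ge0$ gives $n_-\le dn_+$. As $\fru$ contains at most one of any two opposite root spaces, $n_-+n_+\le\dim\cF$. Hence $n_-\le\frac d{d+1}\dim\cF$.
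\end{proof}

\subsection{Proof of theorem \ref{thm:moduli}}
Assume that some $\theta_i$ is not locally constant. Enlarge $K$ and $\Sigma$ so that all data have smooth models over $R$ and the $R$-points of $S$ are dense.

\smallskip\noindent\emph{Choice of a prime.}
Take $c$ from lemma~\ref{lem:long} and choose $N\ge 2$ with
\begin{equation}\label{eq:N}
cN/(d+1)-b^2>\dim S.
\end{equation}
Let $K'$ be the Galois closure of $K$, and $A'$ the Weil restriction of $A$ to $\bbQ$. By \cite{Bog}, the image of $\Gal(\Qbar/K')$ on the $2$-adic Tate module of $A'$ contains an open group of homotheties. Choose a large integer $\lambda$ in this group, a large power $r$ of $2$, and a set $J$ as in lemma~\ref{lem:long}. By Chebotarev there are infinitely many primes $p$, split in $K'$, such that the Frobenius at every $v\mid p$ acts on $A[r]$ by $\lambda$. Take such a $p$ that is odd and prime to $\Sigma$, and above which $\cY_r\to S$ has locally free Hodge and de Rham cohomology.

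\smallskip\noindent\emph{Realizations.}
The algebraic monodromy group is reductive and preserves the Poincar\'e pairing. It is therefore the pointwise stabilizer of its invariants in the cohomology of all powers of a fiber of $\cY_r$. These invariants are the classes coming from smooth compactifications of the fiber powers of $\cY_r\to S$ \cite[4.1.1]{De1}. This description gives $\frg_r$ a $p$-adic and a de Rham realization, compatible with the comparison isomorphisms and the Gauss--Manin connection.

Let $\frh$ be the sum of the ideals in $J$. It is obtained from the kernels of the actions of $\frg_r$ on the eigenspaces of $A[r]$ by taking sums, intersections and Killing complements. The condition defining $J$ is invariant under all automorphisms of the character group of $A[r]$. Hence $\frh$ is defined over $\bbQ$ and has compatible realizations as well. These are a variation of Hodge structure with connected monodromy group $H$, a filtered flat bundle $\frh_{\mathrm{dR}}$ over $K$, and a Galois representation $\frh_{p,s}$ for each integral point $s$. The last is pure of weight zero and crystalline above $p$.

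\smallskip\noindent\emph{Global constraints.}
Choose a minimal Galois stable parabolic subalgebra $\frp_s\subset\frh_{p,s}$. The Galois action on $\frl_s$ is semisimple. Otherwise the unipotent radical of its Zariski closure would give a smaller stable parabolic, by the theorem of Borel and Tits. By Faltings' lemma \cite[lemma~2.3]{LV}, the cohomology of the integral fibers of $\cY_r$ has finitely many semisimplifications. So the $\frl_s$ form finitely many classes of linear representations. Representations into $\Aut(\frl)$ that are conjugate in $\GL(\frl)$ form finitely many conjugacy classes, by Richardson's theorem; compare \cite[lemma~2.6]{LV}. Hence the $\frl_s\otimes\bar\bbQ_p$ form finitely many classes of Lie algebras with Galois action.

Induce $\fru_s$ from $K$ to $\bbQ$ and take the determinant. This character is Hodge--Tate and pure of weight zero, so it has finite order. Thus the degrees of the Hodge filtrations of $\fru_s$ at the places $v\mid p$ add up to zero, and one of them is nonnegative. Passing to a Zariski dense set of points $s$, we may assume that this place $v$, the residue disk of $s$ at $v$, and the class of $\frl_s$ are all fixed.

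\smallskip\noindent\emph{The period map.}
Let $o$ be one of these points. Parallel transport identifies $\frh_{\mathrm{dR},s}\otimes K_v$ with $\frh_{\mathrm{dR},o}\otimes K_v$, compatibly with the crystalline Frobenius \cite[\S3]{LV}. The Hodge filtrations give a $v$-adic period map $\Phi$ from the residue disk to the $H$-orbit $\cF$ of the Hodge filtration at $o$. Indeed, $\Phi$ is given by the same power series over $K$ as the complex period map.

Since $K_v=\bbQ_p$, the Frobenius is linear. Extend scalars to $\bar\bbQ_p$ and let $\phi$ be its semisimple part. Applying $D_{\mathrm{cris}}$ to $\frp_s$, we see that $\Phi$ maps our points into a subvariety $Z$ as in lemma~\ref{lem:dimension}. Frobenius permutes the eigenspaces of $A[r]$ through $\chi\mapsto\chi^{\lambda^{\pm1}}$. So all cycles of $\phi$ on the simple factors of $\frh$ have length at least $N$. This gives $|J|\ge N$ and $\dim\frh^\phi\le b^2|J|/N$. Moreover $\dim\cF\ge c|J|$. By lemma~\ref{lem:dimension} and \eqref{eq:N} we obtain $\codim Z>\dim S$.

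By Bakker and Tsimerman \cite[th.~1.1]{BT}, each analytic component of the preimage of such a $Z$ under the complex period map lies in a proper subvariety of $S$. We transfer this to $\Phi$ as in \cite[\S9.2]{LV}. The rigid analytic set $\Phi^{-1}(Z)$ has finitely many irreducible components in the closed polydisk of radius $|p|$. Consider a component through one of our $K$-points $s$, and recenter the period map at $s$. Under a $K$-isomorphism $\bar\bbQ_p\simeq\bbC$, the two preimages of $Z$ have the same formal completion at $s$. Hence a nonzero algebraic function vanishes on the component. So our points are not Zariski dense, a contradiction. \qed

\subsection{Conclusion of the proof of theorem \ref{thm:C}}
We claim that there is an integer $\nu$ such that, for all $\gamma$ and $r$, the eigenvalues of $\gamma$ on $\bigoplus_{\chi\in\Pi[r]}V_\chi$ have at most $\nu$ distinct absolute values. For the characters in $\Pi^\circ$ this follows from theorem~\ref{thm:moduli}, as $\Pi_u^\circ$ has finitely many connected components. By (S1), the other characters lie in finitely many cosets $\chi_1\Pi(A/B)$, where $B\ne0$ and $\chi_1$ has finite order $n$. Their local systems are direct summands of those attached to $\cY_n\to A/B$. The claim follows by induction on $\dim A$.

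By Benoist \cite{Ben}, the Jordan projections of a Zariski dense subgroup of a real semisimple group generate a closed cone with nonempty interior. In particular they do not lie in a finite union of hyperplanes. So some $\gamma$ separates all restricted weights of the above faithful representation of $\frg_r$, and $\frg_r$ has real rank at most $\nu$. Each $\bbQ$-simple factor has positive real rank, because the monodromy in its adjoint group is discrete and Zariski dense. Thus there are at most $\nu$ such factors. Choose $r_0$ for which their number is largest. Then the surjection $\frg_r\to\frg_{r_0}$ is an isomorphism whenever $r_0\mid r$, and every $\frg_r$ is a quotient of $\frg_{r_0}$. \qed

\section{Proof of the Splitting Criterion}\label{sec:split}

Assume that $(f,a)$ has bounded monodromy, and put $n=\dim S$.

\subsection{Constituents of the twisted cohomology}
For $S$, or a cover that replaces it, let $\alpha\colon S\to C$ be the Albanese morphism of a smooth compactification.

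\begin{lemma}\label{lem:constituents}
After passing to a cover, there is a finite set of local systems $\bbW$ on $S$ such that, for all torsion characters $\chi$, each irreducible summand of $V_\chi$ has the form $\bbW\otimes\alpha^*L_\psi$ with $\psi\in\Pi(C)$.
\end{lemma}

\begin{proof}
For $r$ divisible enough, $\frg=\frg_r\otimes\bbC$ is independent of $r$. It has finitely many irreducible representations of dimension at most $b$. For each one that occurs in some $V_\chi$, choose such a $\chi$, and pass to a cover on which these finitely many $V_\chi$ have connected algebraic monodromy. The representations in question then come from local systems $\bbW$, and
\[V_\chi=\bigoplus_\bbW\bbW\otimes\Hom_\frg(\bbW,V_\chi)\]
for all torsion $\chi$. The second factors have finite monodromy and rank at most $b$. By Jordan's theorem and the finite generation of $\pi_1(S)$, they all become sums of rank one local systems on a single cover.

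The eigenvalues of the local monodromy of $V_\chi$ around a boundary divisor lie in a finite set independent of $\chi$. To see this, restrict to a transversal curve and take a smooth model of the family with normal crossing special fiber. The morphism $a$ extends to this model, hence so does $a^*L_\chi$. So the order of each eigenvalue divides one of the multiplicities of the special fiber. It follows that the above rank one systems have finitely many possible local monodromies. They therefore lie in finitely many cosets of $\alpha^*\Pi(C)$, and we absorb representatives of these cosets into the $\bbW$.
\end{proof}

\subsection{Conclusion of the proof}
By the decomposition theorem, $Rg_*\bbC$ is a sum of shifts of simple perverse sheaves $M$. It suffices to find, for each $M$, a cover on which one simple summand of $M$ has the form \eqref{eq:split}. On a Galois cover the other summands are conjugate to this one, so they have that form too.

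Since $f$ is smooth and $g$ is proper, $M$ is locally acyclic over $S$. So its restriction $M_s$ to a general fiber, suitably shifted, is a nonzero semisimple perverse sheaf of geometric origin. Apply (S3) to a simple summand of $M_s$, obtaining a torsion character $\chi_1$ and a quotient $q\colon A\to A/B$. Then
\[M'={}^pH^{-\dim B}R(q\times\id)_*(M\otimes L_{\chi_1})\]
has positive Euler characteristic on general fibers. By adjunction and simplicity, $M\otimes L_{\chi_1}$ is the shifted pullback of $M'$. Any morphism $S\to A/B$ lifts to $A$ on a cover, so we may replace $(A,M)$ by $(A/B,M')$. By (S2), for general torsion $\chi$ the sheaf $R^{-n}\pr_{S*}(M\otimes L_\chi)$ is now nonzero and the other direct images vanish. This sheaf is a direct summand of one of the local systems in lemma~\ref{lem:constituents}.

Torsion characters are Zariski dense. So for one of the $\bbW$, the locus
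\[\bigl\{(\chi,\psi)\in\Pi(A\times C): H^{-n}\bigl(A\times S,\,M\otimes(L_\chi\boxtimes(\bbW^\vee\otimes\alpha^*L_\psi))\bigr)\ne0\bigr\}\]
dominates $\Pi(A)$. Apply (S1) to the direct image of $M\otimes\bbW^\vee$ on $A\times C$. The locus then contains a translate of $\Pi(A')$, for a quotient $A\times C\to A'$ which is finite on $A$. Compose this quotient map with a suitable homomorphism $A'\to A$ to get a map $(x,c)\mapsto mx+u(c)$ with $m\ge1$. On a cover we can write $u\circ\alpha=ma'$ with $a'\colon S\to A$. Put $\ell(x,s)=x+a'(s)$, and absorb the translating character into $\bbW$. We obtain
\[H^{-n}\bigl(A,\,R\ell_*(M\otimes\bbW^\vee)\otimes L_\chi\bigr)\ne0\quad\text{for all }\chi\in\Pi(A).\]
The morphism $\ell$ is smooth of relative dimension $n$, so $R\ell_*(M\otimes\bbW^\vee)$ lives in perverse degrees $\ge-n$. By (S2), its perverse cohomology $Q$ in degree $-n$ is nonzero. Adjunction gives a nonzero morphism $\ell^*Q\otimes\bbW[n]\to M$. Under the automorphism $(\ell,\pr_S)$ of $A\times S$ the source is an external tensor product, and hence so are its simple subquotients. One of these is a summand of $M$. \qed

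\section{Fibers of dimension at most one}\label{sec:curves}

\subsection{Main result}
From now on we work over $\bbC$.

\begin{theorem}\label{thm:curves}
Let $S$ satisfy condition~\ref{cond}, and let $f\colon\cY\to S$ be a family of canonically polarized varieties. If $(f,a)$ splits and $\dim a(Y_s)\ge\max(1,d-1)$, then $f$ is isotrivial.
\end{theorem}

We will descend $f$ to the complement of a subset of codimension two in an abelian variety.

\subsection{The smooth locus}
One summand of \eqref{eq:split} has support $g(\cY)$. After translating $a$ by the corresponding $a_j$, we have $g(\cY)=X\times S$ for a subvariety $X\subset A$. Put $n=d-\dim X\in\{0,1\}$. If $\dim\Supp Q_j=\dim X$, choose a smooth dense open $X_j\subset\Supp Q_j$ on which $Q_j$ is a shift of a local system $L_j$. Otherwise let $X_j$ be empty. Put
\[\Delta_j=\Supp Q_j\smallsetminus X_j,\qquad U_S=(X\times S)\smallsetminus\bigcup_j\ell_j^{-1}(\Delta_j).\]
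On the smooth variety $U_S$, each $R^ig_*\bbC$ is a sum of local systems $\ell_j^*L_j\otimes\bbW_j$.

\begin{lemma}\label{lem:smooth}
The morphism $g$ is smooth over $U_S$.
\end{lemma}

\begin{proof}
The fibers over $U_S$ have constant Betti numbers. So they have dimension $n$, and $g$ is flat there. The Stein factorization $\cZ\to U_S$ has fibers of constant cardinality, hence is \'etale. This settles the case $n=0$.

If $n=1$, the general fiber of $g^{-1}(U_S)\to\cZ$ has genus $h\ge2$, and any fiber $F_0$ is irreducible. Restrict to a general disk through its base point. After a ramified base change, dominate the family by a semistable one with special fiber $F_0'$. In
\[H^1(F_0)\longrightarrow H^1(F_0')\longrightarrow H^1(F_t)\]
the composite is bijective and the second map is injective, so both are bijective. Hence the dual graph of $F_0'$ is a tree, the genera of its components add up to $h$, and $F_0$ has geometric genus at least $h$. By Riemann--Hurwitz, exactly one component of $F_0'$ dominates $F_0$, and it does so birationally. So $F_0$ is generically reduced, and being Cohen--Macaulay it is reduced. Its arithmetic and geometric genera agree, so it is smooth.
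\end{proof}

\begin{lemma}\label{lem:finite}
If the $j$-th summand occurs in $R^0g_*\bbC$ or $R^1g_*\bbC$ on $U_S$, then $\bbW_j$ has finite monodromy and $L_j$ underlies a polarizable complex variation of Hodge structure.
\end{lemma}

\begin{proof}
This is clear for $R^0$. For $R^1$, take the largest local subsystem of $R^1g_*\bbQ$ which extends to $\ell_j^{-1}(X_j)\simeq X_j\times S$. It is a sum of isotypic components, hence a subvariation, and it extends as a variation of Hodge structure \cite[(4.11)]{Sm}. Its complexification contains $L_j\boxtimes\bbW_j$. For the first claim, restrict to $\{x\}\times S$ and use condition~\ref{cond}(1). For the second, restrict to $X_j\times\{s\}$ and use \cite[1.13]{De2}.
\end{proof}

We pass to a cover on which these $\bbW_j$ are trivial.

\subsection{Descent of the Jacobian}
Let $\alpha\colon S\to C$ be the Albanese morphism of a smooth compactification. It is dominant, and the $a_j$ factor through it. So $U_S=U\times_CS$, where $U\subset X\times C$ is the open set with fibers
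\[U_c=X\smallsetminus\bigcup_j(\Delta_j-a_j(c)).\]
The morphism $U\to C$ is smooth and surjective with connected fibers. Hence $\pi_1(U_c)\to\pi_1(U)\to\pi_1(C)$ is exact for general $c$ \cite[lemma~1.5]{No}. The maps $\pi_1(U_S)\to\pi_1(S)\to\pi_1(C)$ are surjective, and a general $U_c$ is also a fiber of $U_S$. It follows that $\pi_1(U_S)\to\pi_1(U)$ is surjective.

On $U_S$, the local systems $R^0g_*\bbC$ and $R^1g_*\bbC$ are sums of the $\ell_j^*L_j$, so their monodromy factors through $\pi_1(U)$. Therefore $\cZ\to U_S$ is the pullback of a finite \'etale morphism $Z\to U$. The general fiber of $Z\to C$ is irreducible, being dominated by an open subset of some $Y_s$.

If $n=1$, the polarized integral local system given by the $H^1$ of the curves over $\cZ$ descends to $Z$ for the same reason. So does its Hodge filtration. Indeed, by lemma~\ref{lem:finite} and \cite[1.13]{De2}, the variation $R^1g_*\bbC$ is a sum of variations $\ell_j^*L_j$ tensored with constant Hodge structures, and these are defined on $U$. Compatibility with the real structure, the polarization and the sheets of $Z$ holds on the dense image of $U_S$, hence everywhere. We obtain a principally polarized abelian scheme $\mathcal J\to Z$ whose pullback to $\cZ$ is the relative Jacobian.

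We use the Torelli theorem in the form given by Serre \cite{Se}. An isomorphism of polarized Jacobians is induced by a unique isomorphism of curves in the hyperelliptic case, and is so up to sign otherwise. Consequently the generic curve over $\cZ$ descends to $\bbC(Z)$, and its Jacobian is the quadratic twist of $\mathcal J$ by an element $\epsilon\in\bbC(Z)^\times$ that becomes a square in $\bbC(\cZ)$. We take $\epsilon=1$ if this curve is hyperelliptic or if $n=0$. Since $\bbC(Z)$ is a regular extension of $\bbC(C)$, we may choose $\epsilon$ in $\bbC(C)$, and it is a square in $\bbC(S)$.

Let $C'$ be the normalization of $C$ in $\bbC(C)(\sqrt\epsilon)$, and let $\alpha'\colon S\to C'$ lift $\alpha$. Taking the canonical model of the descended function field, we see that the generic fiber of $f$ descends to a canonically polarized variety $Y_\eta$ over $\bbC(C)$, together with its morphism to $X$.

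\subsection{Descent of the family}

\begin{lemma}\label{lem:descent}
There is an open subset of $C$ containing $\alpha(S)$, with preimage $C^\circ\subset C'$, such that $Y_\eta$ extends to a family $\cY'\to C^\circ$ of canonically polarized varieties with a morphism $a\colon\cY'\to X$.
\end{lemma}

\begin{proof}
We first construct a smooth morphism $W\to C'$, in general not proper, with three properties. Its image contains $\alpha'(S)$, its generic fiber is birational to the base change of $Y_\eta$, and no component of any fiber is uniruled. If $n=0$ take $W=Z$. If $n=1$, let $Z'\subset Z$ be the open set where $\mathcal J$ is indecomposable. The Torelli morphism is finite over the stack of indecomposable principally polarized abelian varieties, and $Z'\times_CC'$ is normal. So the generic curve extends to a smooth proper curve $W$ over $Z'\times_CC'$, as required.

Let $\mathsf N$ be the coarse space of the separated Deligne--Mumford stack of canonically polarized varieties with a morphism to $A$. Let $C^\sharp\subset C'\times\mathsf N$ be the closure of the graph of the rational map defined by $Y_\eta$. It contains the image of $S$. The stack has a finite cover by a scheme. Hence the family extends to $\tilde\cY\to\tilde C$, where $\tilde C$ is the normalization of $C^\sharp$ in a finite Galois extension. The Galois group $G$ acts on $\tilde\cY$ by separatedness.

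Let $\tilde c\in\tilde C$ lie over a point $c$ in the image of $W$. Take a smooth curve mapping to $\tilde C$, through $\tilde c$ and a general point. Over this curve $W$ and $\tilde\cY$ are birational. An exceptional divisor over a smooth variety is ruled \cite[VI.1.2]{Ko1}. So this birational map is an isomorphism at the generic points of the special fibers, and it induces a birational map $W_c\dashrightarrow\tilde Y_{\tilde c}$ over $A$. This has two consequences.

First, $c$ determines the image of $\tilde c$ in $\mathsf N$. By Zariski's main theorem, $C^\sharp\to C'$ is an open immersion above the image of $W$. We restrict to this open set, which contains $\alpha'(S)$.

Second, let $\cE_m$ be the bundle of relative $m$-canonical forms of $\tilde\cY$. Its sections pull back to the normal variety $W\times_{C'}\tilde C$, compatibly with $G$. The induced map $\cE_{m,\tilde c}\to H^0(W_c,\omega^{\otimes m})$ is injective, as one sees over the above curve. So the stabilizer of $\tilde c$ acts trivially on $\cE_{m,\tilde c}$. The bundles $\cE_m$ therefore descend to $\tilde C/G$, and with them the family and its morphism to $X$.

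Finally, extensions over normal bases are unique. So the largest open subset of $C'$ over which the family extends is stable under $\Gal(C'/C)$.
\end{proof}

By condition~\ref{cond}(2), the complement of $C^\circ$ in $C'$ has codimension at least two.

\subsection{The hyperelliptic locus}

\begin{proposition}\label{prop:etale}
The morphism $C'\to C$ is \'etale.
\end{proposition}

\begin{proof}
Assume that its branch divisor $D$ is nonempty. Then $n=1$ and the generic curve is not hyperelliptic. The involution $\sigma$ of $C'$ acts on $\cY'$ and preserves $a$. Let $t_0\in C^\circ$ lie over a point $c_0\in D$. Then $\sigma$ induces an involution $\iota$ of $Y'_{t_0}$ over $X$. By the definition of $\epsilon$, it acts trivially on the $H^0$ and by $-1$ on the $H^1$ of a general fiber of $Y'_{t_0}\to X$. So it is the hyperelliptic involution on each component of that fiber. In particular $\mathcal J$ is not isotrivial. Hence some $L_j$ occurring in $R^1$ has infinite monodromy, and $\mathcal J$ is not isotrivial on a general fiber of $Z\to C$ either.

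\smallskip\noindent\emph{Step 1: Reduction to surfaces.}
Write $X\smallsetminus U_c=\bigcup_k(E_k-b_k(c))$, with $E_k$ irreducible and $b_k\colon C\to A$. Include the components of the singular locus of $X$ with $b_k=0$, and list no family twice. For $k\ne k'$, the set of $c$ with $E_k-b_k(c)=E_{k'}-b_{k'}(c)$ is empty or a coset of a proper algebraic subgroup. We call it a \emph{collision coset}. If one of the divisors $E_k-b_k(c)$ moves with $c$, then $X$ is stable under the corresponding translations, so this divisor never lies in the singular locus.

Let $\Gamma$ be the normalization of a general complete intersection curve in $X$. For $c$ near $c_0$, the preimage of $X\smallsetminus U_c$ in $\Gamma$ consists of points $\lambda_i(c)$ depending holomorphically on $c$. If $\lambda_i(c_0)=\lambda_{i'}(c_0)$ with $i\ne i'$, then $c_0$ lies in a collision coset and
\begin{equation}\label{eq:slopes}
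d\lambda_i\ne d\lambda_{i'}\quad\text{on }T_{c_0}C.
\end{equation}
Indeed, an invariant vector field that is not tangent to the stabilizer of a divisor is transverse to that divisor at a general point.

By Bertini, pulling back to $\Gamma$ gives a smooth proper family of surfaces over a small $\sigma$-stable neighborhood $T$ of $t_0$. Write $a_t$ for the maps of these surfaces to $\Gamma$. By lemma~\ref{lem:smooth}, for general $t$ the critical values of $a_t$ are among the $\lambda_i(t)$. Let $K_1,\dots,K_m$ be the connected components of the critical locus of $a_{t_0}$. We say that $\lambda_i$ is \emph{attached} to $K_l$ if $a=\lambda_i$ on an irreducible component of the relative critical locus that meets $K_l$ and surjects onto $T$. Fix a coordinate on $\Gamma$ near each critical value of $a_{t_0}$.

\smallskip\noindent\emph{Step 2: Two functions attached to the same $K_l$ have the same derivative along every holomorphic arc in $T$ starting at $t_0$.}
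Pull the family back to the arc, with coordinate $u$. The total space is smooth, and on the relative critical locus we have $da=\kappa\,du$ for a holomorphic function $\kappa$. This function is constant on the compact connected set $K_l$. If $\lambda_i$ is attached to $K_l$, a ramified cover of the arc lifts to the corresponding component, starting in $K_l$. Along this lift $d\lambda_i=\kappa\,du$. So the derivative of $\lambda_i$ at $u=0$ is $\kappa(K_l)$.

\smallskip\noindent\emph{Step 3: Some $K_l$ has two different functions attached to it.}
Suppose not. Let $\mu_l$ be the function attached to $K_l$, or the constant $a(K_l)$ if there is none. Since $\sigma$ preserves the $\lambda_i$, components exchanged by $\iota$ have the same $\mu_l$. Trivialize the family differentiably along a general arc starting at $t_0$. Choose cutoff functions $\rho_l$ with small disjoint supports, equal to $1$ near $K_l$ and permuted by $\iota$. Let $t_1\ne t_0$ be a point of the arc close to $t_0$. For $t$ on a path from $t_0$ to $t_1$ in the arc, put
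\[a'_t=a_t+\sum_l\rho_l\cdot\bigl(\mu_l(t_1)-\mu_l(t)\bigr).\]
This small perturbation creates no critical points on the supports of the $d\rho_l$. So all critical values of all the $a'_t$ lie in the fixed finite set of the $\mu_l(t_1)$. By Ehresmann's theorem, $a'_{t_1}=a_{t_1}$ and $a'_{t_0}$ define isomorphic surface bundles over its complement. The second map is $\iota$-invariant. Hence, on each component of the Stein factorization of $a_{t_1}$, the monodromy in the mapping class group commutes with a hyperelliptic involution.

By Imayoshi and Shiga \cite{IS}, a nonconstant equivariant holomorphic map from the universal cover of an algebraic curve to Teichm\"uller space is determined by its monodromy. So our classifying map is either constant or fixed by the involution. The fibers of $a_{t_1}$ are thus locally constant in moduli or hyperelliptic. For general $\Gamma$ and $t_1$, both options contradict the first paragraph of the proof.

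\smallskip\noindent\emph{Step 4: Conclusion.}
By step 3, the point $c_0$ lies in a collision coset. This applies to a general point of any component of $D$. So these components are translates of abelian subvarieties of codimension one. Each of them is smooth, and hence lifts isomorphically to $C'$. If two of them passed through $c_0$, their tangent spaces would span $T_{c_0}C$, and steps 2 and 3 would contradict \eqref{eq:slopes}. Thus no point of $\alpha(S)$ lies on two components of $D$. The divisor $\alpha^*D$ is divisible by two, since $\epsilon$ is a square in $\bbC(S)$. So the same holds for $\alpha^*D_1$, where $D_1$ is any component. But $D_1$ is a fiber of a morphism from $C$ to an elliptic curve, which contradicts condition~\ref{cond}(3).
\end{proof}

\subsection{Conclusion of the proof of theorem \ref{thm:curves}}
By proposition~\ref{prop:etale}, the variety $C'$ is abelian. Suppose that $\cY'\to C^\circ$ is not isotrivial. By Viehweg and Zuo \cite[th.~1.4]{VZ}, some symmetric power of the logarithmic cotangent bundle of a compactification of $C^\circ$ then contains a line bundle of positive Iitaka dimension. This gives two symmetric differentials on $C^\circ$ whose ratio is a nonconstant function. They extend to $C'$, because the complement of $C^\circ$ has codimension at least two. So they are translation invariant, which is absurd. Hence $\cY'$ is isotrivial, and so is $\cY$. \qed

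\section{Morse forms}

\subsection{Main result}

\begin{theorem}\label{thm:morse}
Let $f\colon\cY\to S$ be a family of canonically polarized varieties such that $(f,a)$ splits. If one fiber has linked Morse forms with respect to $a$, then $f$ is isotrivial.
\end{theorem}

\subsection{A rigidity lemma}
The next lemma replaces a Torelli theorem for the fibers of $a$. Its proof combines a Koszul complex with Nakano vanishing, in the spirit of Zhang's theorem that one-forms on canonically polarized varieties have zeros \cite{Zh}.

\begin{lemma}\label{lem:rigid}
Let $\cY$ be a family of canonically polarized varieties over a disk, with central fiber $Y$. Let $\tilde\xi$ be a holomorphic one-form on $\cY$ whose restriction $\xi$ to $Y$ is Morse. If $\tilde\xi$ vanishes at every zero of $\xi$, then the Kodaira--Spencer class in $H^1(Y,T_Y)$ is zero.
\end{lemma}

\begin{proof}
By hypothesis, $\xi\colon T_Y\to\cO_Y$ and $\tilde\xi\colon T_\cY|_Y\to\cO_Y$ have the same image, namely the ideal of the zeros of $\xi$. We get an exact sequence
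\[0\longrightarrow\ker\xi\longrightarrow\ker\tilde\xi\longrightarrow\cO_Y\longrightarrow0.\]
So the Kodaira--Spencer class comes from $H^1(Y,\ker\xi)$. As $\xi$ has isolated zeros, the Koszul complex $\cdots\to\bigwedge^3T_Y\to\bigwedge^2T_Y$ resolves $\ker\xi$. By the Akizuki--Nakano theorem,
\[H^{p-1}(Y,\textstyle\bigwedge^pT_Y)=H^{p-1}(Y,\Omega_Y^{d-p}\otimes\omega_Y^{-1})=0\qquad\text{for all }p.\]
Hence $H^1(Y,\ker\xi)=0$.
\end{proof}

\subsection{Proof of theorem \ref{thm:morse}}
Let $O\subset S\times H^0(A,\Omega^1_A)$ be the dense open set of pairs $(s,\xi)$ such that $a_s^*\xi$ is Morse. The zeros of these forms give a finite \'etale morphism $I\to O$.

Let $(z,s,\xi)\in I$. By proper base change, the vanishing cycles of $Ra_{s*}\bbC$ at $a(z)$ with respect to a local primitive of $\xi$ are nonzero: each zero above $a(z)$ contributes one dimension. By \eqref{eq:split}, the point $(a(z)+a_j(s),\xi)$ therefore lies in the singular support of some $Q_j$. This singular support has dimension $\dim A$, so its fiber over a general $\xi$ is finite. By (S3), that fiber is empty if $Q_j$ has Euler characteristic zero.

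Thus each component of $I$ has an index $j$, with $Q_j$ of nonzero Euler characteristic, such that $a(z)+a_j(s)$ stays constant when $\xi$ is general and fixed and $z$ moves with $s$. The form $(\ell_j\circ g)^*\xi$ on $\cY$ then vanishes on this local section of $f$ and on $T_zY_s$. So it vanishes at $z$.

One index $j$ serves for all components of $I$. In case (a) this holds because $I$ is connected. In case (b) it holds because at most one $Q_j$ has nonzero Euler characteristic. Now apply lemma~\ref{lem:rigid} to $(\ell_j\circ g)^*\xi$, for general $(s,\xi)$ and any disk through $s$. The Kodaira--Spencer map vanishes generically, so $f$ is isotrivial. \qed

\end{document}
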